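\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\NN{\mathbb{N}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\kk{\Bbbk}
\newcommand\ba{\mathbf{a}}
\newcommand\bb{\mathbf{b}}
\newcommand\bc{\mathbf{c}}
\newcommand\bh{\mathbf{h}}
\newcommand\bq{\mathbf{q}}
\newcommand\one{\mathbf{1}}
\newcommand\zero{\mathbf{0}}
\newcommand\sA{\mathscr{A}}
\newcommand\cP{\mathcal{P}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\hreg}{hreg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\lk}{lk}

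\title[Stanley depth and the square root of the depth]
{Stanley depth of squarefree modules and the square root of the depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a constant factor, how small the Stanley depth of a squarefree module of given depth can be. For every $d$ we construct a squarefree monomial ideal $I$ in $19d$ variables such that $S/I$ is Cohen--Macaulay of dimension $d$ over every field, while both $S/I$ and $I$ have Stanley depth $O(\sqrt d)$. A theorem of Fl{\o}ystad and Herzog implies that this order is optimal. The construction also gives, for every $k$, a $k$-fold acyclic simplicial complex all of whose partitions into Boolean intervals contain an interval of rank at most an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $\kk$, and give $S=\kk[x_1,\ldots,x_n]$ its fine $\ZZ^n$-grading. Let $M$ be a finitely generated $\ZZ^n$-graded $S$-module. A \emph{Stanley decomposition} writes the graded vector space $M$ as
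$$M=\bigoplus_{i=1}^r m_i\,\kk[Z_i],$$
where $m_i$ is homogeneous, $Z_i$ is a set of variables, and $m_i\,\kk[Z_i]$ is free over $\kk[Z_i]$. The \emph{Stanley depth} $\sdepth M$ is the largest value of $\min_i\#Z_i$ among all such decompositions. The study of this invariant grew out of the following prediction.

\begin{conj}[Stanley \cite{St82}]\label{conj}
One always has $\sdepth M\ge\depth M$.
\end{conj}

The case of greatest combinatorial interest is that of Stanley--Reisner rings $\kk[\Delta]=S/I_\Delta$. If $\Delta$ is Cohen--Macaulay, the inequality for $\kk[\Delta]$ says exactly that $\Delta$ is partitionable \cite{HSY}. These rings and their defining ideals are examples of the \emph{squarefree modules} of Yanagawa \cite{Y}. Okazaki and Yanagawa \cite{OY} used skeletons to reduce the conjecture to Cohen--Macaulay modules, both in general and within the squarefree category. Extending work of Soleyman Jahan \cite{SJ}, they also translated it by Alexander duality into a statement on regularity.

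Conjecture~\ref{conj} is false. Duval, Goeckner, Klivans and Martin \cite{DGKM} found a Cohen--Macaulay complex with $\depth\kk[\Delta]=4$ and $\sdepth\kk[\Delta]=3$, and a balanced counterexample was given in \cite{JV}. The natural question is then how much of the conjecture survives. Katth\"an \cite{K} proposed a conjecture which would give $\sdepth S/I\ge\depth S/I-1$ and $\sdepth I\ge\depth I$ for all monomial ideals $I$. One might at least hope that the Stanley depth of $\kk[\Delta]$ is bounded below by a fixed proportion of its depth.

We answer the question for squarefree modules, up to a constant factor: \emph{the correct lower bound is the square root of the depth}. In Theorem~\ref{main} we show that there is an absolute constant $C$ with the following property. For every $d\ge1$ there is a simplicial complex $\Delta$ on $19d$ vertices such that $\kk[\Delta]$ is Cohen--Macaulay of dimension $d$ for every field $\kk$, and
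$$\sdepth\kk[\Delta]\le C\sqrt d,\qquad \sdepth I_\Delta\le C\sqrt d.$$
In the other direction, every nonzero squarefree module satisfies
$$\sdepth M\ge\sqrt{2\depth M}-3.$$
This lower bound (Proposition~\ref{lower}) is an easy consequence of a theorem of Fl{\o}ystad and Herzog \cite{FH}, so our contribution is the upper bound. The lower bound uses only the dimensions of the associated primes. Thus, in the worst case and up to a constant, Cohen--Macaulayness of a complex guarantees no more Stanley depth than purity does.

Our method also applies to a second conjecture of Stanley \cite{St93}, which predicted that a $k$-fold acyclic complex can be partitioned into Boolean intervals of rank $k$. Doolittle and Goeckner \cite{DG} disproved it. In Theorem~\ref{acyclic} we show that the rank $k$ cannot be replaced by any function of $k$ tending to infinity.

The proof has two steps. In \S3 we work with subsets of a small box in $\NN^m$. We find a set whose module has no Betti number in a degree of full support, but which cannot be partitioned into lines parallel to the axes, even fractionally. The starting point is a small relative complex from \cite{DGKM}, and the idea of making several copies compete for common points also comes from that paper. In \S4 we replace each coordinate of the box by a block of $d$ variables. The condition on Betti numbers then gives depth at least $d$. On the other hand, averaging a Stanley decomposition of large Stanley depth over the permutations of the blocks produces an approximate fractional partition into lines. This averaging extends the count by degrees which bounds the Stanley depth of squarefree Veronese ideals (see \cite{KSSY}). The main results are deduced in \S\S5--6.

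\section{Preliminaries}

We write $\preceq$ for the componentwise order on $\NN^m$, and $[\ba,\bb]$ for its intervals. Put $\zero=(0,\ldots,0)$, $\one=(1,\ldots,1)$ and $|\ba|=\sum_l a_l$. A \emph{box} is an interval $[\zero,\bq]$ with $\bq\succeq\one$. A subset $X$ of a box is \emph{convex} if $[\ba,\bb]\subset X$ whenever $\ba,\bb\in X$. A subset $X'\subset X$ is an \emph{upper set} of $X$ if $\ba\in X'$, $\bb\in X$ and $\ba\preceq\bb$ imply $\bb\in X'$.

For a convex set $X\subset[\zero,\bq]$, let $\kk[X]$ be the module over the polynomial ring in $m$ variables with basis
$$\{\,x^\bb\mid \bb\in\NN^m,\ \bb\wedge\bq\in X\,\},$$
where $\wedge$ is the componentwise minimum. A product of monomials is set to zero if it is not in this basis. Then $\kk[X]$ is a quotient of two monomial ideals, and it is positively $\bq$-determined in the sense of Miller \cite{M}. If $X'$ is an upper set of $X$, we have an exact sequence
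\begin{equation}\label{ses}
0\longrightarrow\kk[X']\longrightarrow\kk[X]\longrightarrow\kk[X\setminus X']\longrightarrow0.
\end{equation}
We put $X^*:=\{\bq-\bb\mid\bb\in X\}$, so that $\kk[X^*]$ is the Alexander dual $\sA_\bq(\kk[X])$.

A \emph{Betti degree} of a module $M$ is a vector $\bb$ with $\Tor_i(M,\kk)_\bb\ne0$ for some $i$. All Betti degrees of a positively $\bq$-determined module lie in $[\zero,\bq]$ (see \cite{M}).

Squarefree modules are the positively $\one$-determined ones. In this case we identify $[\zero,\one]$ with the power set $2^V$ of the set $V$ indexing the variables. A squarefree module amounts to a family of vector spaces $M_\tau$, $\tau\subset V$, with compatible maps $M_\tau\to M_{\tau'}$ for $\tau\subset\tau'$. For a simplicial complex $\Delta\subset2^V$, the module $\kk[\Delta]$ is the Stanley--Reisner ring, and $\kk[2^V\setminus\Delta]=I_\Delta$. The \emph{rank} of an interval $[\sigma,F]\subset2^V$ is $\#(F\setminus\sigma)$. For $X\subset2^V$ we put $X^{\le s}:=\{\tau\in X\mid\#\tau\le s\}$. We need three known facts.

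\begin{lem}\label{known}
Let $X\subset2^V$ be convex, and let $\Delta\subset 2^V$ be a simplicial complex.
\begin{enumerate}
\item We have $\sdepth\kk[X]\ge s$ if and only if $X$ can be partitioned into intervals $[\sigma,F]$ with $\#F\ge s$.
\item Whether $\sdepth\kk[X]\ge s$ holds depends only on $X^{\le s}$.
\item If $\depth\kk[\Delta]\ge d$, then $\kk[\Delta^{\le d}]$ is Cohen--Macaulay of dimension $d$.
\end{enumerate}
\end{lem}

For (1) see \cite{HVZ} or \cite[Proposition~2.4]{OY}. Part (2) is a case of \cite[Proposition~4.5]{OY}. Part (3) is the usual description of depth by skeletons, for which see \cite[\S5.1]{BH}.

\begin{thm}[Fl{\o}ystad--Herzog {\cite[\S3]{FH}}]\label{FH}
Let $s$ be the largest integer with $(2s+1)(s+1)\le n+1$. Then every nonzero squarefree monomial ideal in $n$ variables has Stanley depth at least $2s+1$.
\end{thm}

The maximality of $s$ gives $(2s+4)^2>2n$, so $2s+1>\sqrt{2n}-3$.

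\begin{prop}\label{lower}
If $M\ne0$ is a squarefree module of depth $d$, then $\sdepth M\ge\sqrt{2d}-3$.
\end{prop}

\begin{proof}
Every nonzero submodule of $M$ has dimension at least $d$, by \cite[Proposition~1.2.13]{BH}. We prove the bound for all squarefree modules with this property, by induction on $\sum_{\tau\subset V}\dim_\kk M_\tau$.

Take $F$ of maximal size with $M_F\ne0$. Then $\#F=\dim M\ge d$. Let $\varphi$ be a nonzero linear form on $M_F$, and put $S_F:=S/(x_i\mid i\notin F)$. Define a homomorphism $M\to S_F$ by sending $y\in M_\tau$ to $\varphi(x^{F\setminus\tau}y)\,x^\tau$ if $\tau\subset F$, and to $0$ otherwise. Its image is a nonzero squarefree monomial ideal of $S_F$, which satisfies the bound by Theorem~\ref{FH}. Its kernel is zero or satisfies the bound by induction. Finally, the Stanley depth of an extension is at least the minimum of those of its two ends \cite[Lemma~2.1]{OY}.
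\end{proof}

\section{Locally acyclic sets and ruled sets}

A \emph{line in direction $l$} of a box $[\zero,\bq]$ is a set of $q_l+1$ points obtained by fixing all coordinates except the $l^{\rm th}$.

\begin{dfn}
Let $X\subset[\zero,\bq]$ be convex.

(1) $X$ is \emph{locally acyclic} if, for every field $\kk$, each Betti degree of $\kk[X]$ has a zero coordinate.

(2) $X$ is \emph{ruled} if its indicator function $\chi_X$ is a linear combination of indicator functions of lines with nonnegative real coefficients.
\end{dfn}

In (2), every line with a positive coefficient is contained in $X$. For $\bq=\one$, a simplicial complex is locally acyclic if and only if it is acyclic over every field, and then it is a disjoint union of lines by Stanley's theorem \cite{St93}. We will see that the implication fails in boxes with longer sides.

\begin{lem}\label{closure}
Let $X\subset[\zero,\bq]$ be convex.
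\begin{enumerate}
\item Let $X'$ be an upper set of $X$. If two of $X'$, $X$, $X\setminus X'$ are locally acyclic, so is the third.
\item Every box is locally acyclic. If $X$ is locally acyclic and $Y$ is a convex subset of another box, then $X\times Y$ is locally acyclic.
\item If $X$ is locally acyclic, so is $X^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{ses} and the long exact sequence of $\Tor$.

The module of a box is the polynomial ring itself. Moreover $\kk[X\times Y]=\kk[X]\otimes_\kk\kk[Y]$, and this module is resolved by the tensor product of the minimal free resolutions of the factors. This gives (2).

For $\one\preceq\bb\preceq\bq$, the degree $\bb$ part of the Koszul complex of $\kk[X]$ has a basis indexed by $X\cap[\bb-\one,\bb]$. By the self-duality of the Koszul complex, its $\kk$-dual is, after renumbering the terms, the degree $\bq-\bb+\one$ part of the Koszul complex of $\kk[X^*]$. This gives (3).
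\end{proof}

Our basic example lies in the box $G_0:=\{0,1\}^3\times\{0,1,2\}^2$. We write its points as monomials of $\kk[u,v,w,y,z]$. Consider the ideals
$$I=(uv,\ uwy,\ vwz,\ uy^2,\ vz^2,\ y^2z^2)\ \supset\ J=(y^2z^2,\ uwyz^2,\ vwy^2z).$$
Let $R\subset G_0$ be the convex set of those monomials which lie in $I$ but not in $J$. Then $\kk[R]=I/J$.

\begin{lem}\label{R}
The set $R$ is locally acyclic.
\end{lem}

\begin{proof}
Add the generators of $I$ one at a time, in the order listed. The table shows, for each generator $g$, the colon ideal $(\text{earlier generators}):g$, and a variable which occurs neither in $g$ nor in the generators of that colon ideal.
$$
\begin{array}{l|cccccc}
g&uv&uwy&vwz&uy^2&vz^2&y^2z^2\\ \hline
\text{colon ideal}&0&(v)&(u)&(v,w)&(u,w)&(u,v)\\
\text{absent variable}&w&z&y&z&y&w
\end{array}
$$
Each factor of the resulting filtration of $I$ is resolved by a shifted Koszul complex, whose degrees all vanish at the absent variable. Hence every Betti degree of $I$ has a zero coordinate. The same holds for $J$, where the colon ideals are $0,(y),(z)$ and the absent variables are $w,v,u$. The long exact sequence of $\Tor$ now gives the assertion for $I/J$.
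\end{proof}

We single out three points of $R$:
$$p:=uvwyz,\qquad p':=uwyz,\qquad p'':=vwyz.$$
The lines through $p'$ in the directions $u,w,y$ have lowest points $wyz$, $uyz$, $uwz$, none of which is in $I$. The example is symmetric under the simultaneous exchange $u\leftrightarrow v$, $y\leftrightarrow z$. So we have the following.

\begin{lem}\label{forced}
Let $\ell$ be a line of $G_0$ through $p'$ or $p''$ whose lowest point is in $R$. Then $\ell$ contains $p$, $uwyz^2$ or $vwy^2z$.
\end{lem}

\begin{rem}
(1) The only line in $R$ through $p'$ is $\{p',p\}$, and the only one through $p''$ is $\{p'',p\}$. Since these meet, $R$ is not ruled.

(2) The module $I/J$ comes from the relative complex $Q'$ of \cite[Remark~3.6]{DGKM}. One replaces its vertices $1,4,5,7,8,9$ by $u$, $v$, $vwz$, $z^2$, $uwy$, $y^2$, and products by least common multiples.
\end{rem}

To treat rings and ideals rather than subquotients, we need an upper set of a box.

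\begin{prop}\label{gadget}
There are a box $[\zero,\bq]\subset\NN^{19}$ and an upper set $X$ of it such that both $X$ and $[\zero,\bq]\setminus X$ are locally acyclic, and neither is ruled.
\end{prop}

\begin{proof}
We first place a copy of $R$ on each edge of a cube. Regard $\Xi:=\{(1,2),(2,1)\}^3$ as the vertex set of a $3$-dimensional cube. An edge in direction $i$ joins two vertices which differ only in their $i^{\rm th}$ entry. Let $G_1\subset\NN^{17}$ be the box with coordinates
$$u_\xi\in\{0,1\}\ \ (\xi\in\Xi),\qquad w_i\in\{0,1\},\quad y_i,z_i\in\{0,1,2\}\ \ (i=1,2,3).$$
For $\xi\in\Xi$, let $\bh_\xi\in G_1$ be the point with $u_\xi=0$, with all other $u$- and $w$-coordinates equal to $1$, and with $(y_i,z_i)=\xi_i$ for all $i$.

Let $E=\{\xi,\eta\}$ be an edge in direction $i$, with $\xi_i=(1,2)$ and $\eta_i=(2,1)$. Define an order embedding $\iota_E:G_0\to G_1$ as follows. The coordinates $u,v,w,y,z$ are copied to $u_\eta,u_\xi,w_i,y_i,z_i$ respectively, and we call these five coordinates \emph{active} for $E$. The other twelve coordinates take the common values that they have in $\bh_\xi$ and $\bh_\eta$. These values are positive. By construction,
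\begin{equation}\label{ends}
\iota_E(uwyz^2)=\bh_\xi,\qquad \iota_E(vwy^2z)=\bh_\eta.
\end{equation}
The set $R_E:=\iota_E(R)$ is the product of $R$ and a point, so it is convex and locally acyclic.

We claim that points of different sets $R_E$ are incomparable. Suppose that $\ba\preceq\bb$ with $\ba\in R_E$, $\bb\in R_{E'}$ and $E\ne E'$. Let $i,j$ be the directions of $E,E'$. Since $(1,2)$ and $(2,1)$ are incomparable, the vertices of $E$ and $E'$ have the same $k^{\rm th}$ entry for every $k\notin\{i,j\}$. Hence $i\ne j$, and the two edges have a common vertex $\xi$. Write $E'=\{\xi,\zeta\}$. The point $\ba$ has $u_\zeta=w_j=1$ and $(y_j,z_j)=\xi_j$. Thus $\bb$ is at least $\bh_\xi$ in each of the five coordinates active for $E'$. By \eqref{ends}, the monomial $\iota_{E'}^{-1}(\bb)$ lies in $J$. This contradiction proves the claim.

It follows that $Y:=\bigcup_E R_E$ is convex and that $\kk[Y]=\bigoplus_E\kk[R_E]$. So $Y$ is locally acyclic. Let $P_1$ be the upper set of $G_1$ generated by $Y$. By convexity, $P_0:=P_1\setminus Y$ is also an upper set of $G_1$. Define the upper set
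$$P:=(P_0\times\{0\})\cup(P_1\times\{1\})\ \subset\ G:=G_1\times\{0,1\}.$$
It contains the upper set $P_0\times\{0,1\}$, with complement $Y\times\{1\}$. By Lemma~\ref{closure}, these two sets are locally acyclic, and hence so is $P$.

Next we show that $P$ is not ruled. Identify $G_1$ with $G_1\times\{1\}$, and put
$$A:=\{\iota_E(p'),\iota_E(p'')\mid E\text{ an edge}\},\quad
B:=\{\iota_E(p)\mid E\text{ an edge}\}\cup\{\bh_\xi\mid\xi\in\Xi\}.$$
Then $A\subset P$ is an antichain of $24$ points, and $\#B\le20$. Let $\ell\subset P$ be a line through a point $\ba\in A\cap R_E$. Since $\ba\notin P_0$, the line $\ell$ lies in $G_1\times\{1\}$. Its lowest point $\bc$ belongs to $P_1$, so $\bb\preceq\bc\preceq\ba$ for some $\bb\in Y$. The claim gives $\bb\in R_E$, and convexity gives $\bc\in R_E$. As the inactive coordinates are positive on $R_E$, the direction of $\ell$ is active for $E$. By Lemma~\ref{forced} and \eqref{ends}, $\ell$ meets $B$.

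A line contains at most one point of the antichain $A$. Hence $\#(\ell\cap A)\le\#(\ell\cap B)$ for every line $\ell\subset P$. An expression $\chi_P=\sum_\ell c_\ell\chi_\ell$ with $c_\ell\ge0$ would therefore give
$$24=\sum_\ell c_\ell\,\#(\ell\cap A)\le\sum_\ell c_\ell\,\#(\ell\cap B)\le20.$$
So $P$ is not ruled, and neither is $P^*$.

Finally we combine $P$ and $P^*$. At least six of the eight coordinates $u_\xi$ equal $1$ at each point of $P$, and at most two do at each point of $P^*$. Thus $P\subset G\setminus P^*$, and
$$X:=(P\times\{1\})\cup((G\setminus P^*)\times\{2\})\cup(G\times\{3\})$$
is an upper set of $[\zero,\bq]:=G\times\{0,1,2,3\}$. By Lemma~\ref{closure}, each layer of $X$ is locally acyclic, and hence so are $X$ and its complement. Neither $X$ nor its complement contains a line in the last direction. So if one of them were ruled, all its layers would be ruled. But $P$ is a layer of $X$, and $P^*$ is a layer of the complement.
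\end{proof}

\section{Inflation of convex sets}

Fix a box $[\zero,\bq]\subset\NN^m$ and positive integers $d,t$. Let $V=V_1\sqcup\cdots\sqcup V_m$, where each \emph{block} $V_l$ has $d$ elements, and put $S=\kk[x_i\mid i\in V]$. Define an order preserving map $\pi:2^V\to[\zero,\bq]$ by
$$\pi(\tau)_l:=\min\bigl\{\,q_l,\ \max\{0,\ \#(\tau\cap V_l)-t\}\,\bigr\}.$$

\begin{dfn}
The \emph{inflation} of a convex set $X\subset[\zero,\bq]$ is the convex set
$$X_{d,t}:=\pi^{-1}(X)\subset2^V.$$
\end{dfn}

\begin{prop}\label{depth}
If $X$ is locally acyclic, then every Betti degree of $\kk[X_{d,t}]$ is disjoint from some block. In particular, $\depth\kk[X_{d,t}]\ge d$.
\end{prop}

\begin{proof}
For a positively $\bq$-determined module $M$, let $\pi^*M$ be the squarefree $S$-module with $(\pi^*M)_\tau=M_{\pi(\tau)}$, whose maps are the multiplication maps of $M$. The functor $\pi^*$ is exact, and $\pi^*\kk[X]=\kk[X_{d,t}]$.

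Apply $\pi^*$ to the minimal free resolution of $\kk[X]$. A free summand generated in degree $\bb\in[\zero,\bq]$ becomes the ideal
$$I_\bb=\bigl(\,x^\tau\mid \#(\tau\cap V_l)\ge t+b_l\ \text{ for all $l$ with $b_l>0$}\,\bigr).$$
By assumption $b_l=0$ for some $l$. The minimal generators of $I_\bb$ then involve no variable from $V_l$, so its Betti degrees are disjoint from $V_l$.

Let $\tau\subset V$ meet every block. We have shown that $\kk[X_{d,t}]$ has a finite resolution by modules $L$ with $\Tor_i^S(L,\kk)_\tau=0$ for all $i$. Splitting it into short exact sequences, we get $\Tor^S_i(\kk[X_{d,t}],\kk)_\tau=0$ for all $i$. This is the first assertion.

The Koszul complex shows that $\Tor_i^S(\kk[X_{d,t}],\kk)_\tau=0$ for $i>\#\tau$. So the projective dimension is at most $\#V-d$, and the Auslander--Buchsbaum formula gives the second assertion.
\end{proof}

The next result is the combinatorial counterpart. The essential point is that $\lambda$ depends on neither $d$ nor $t$.

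\begin{prop}\label{partition}
Assume that $X$ is not ruled. Then there is a constant $\lambda=\lambda(X)\ge 1$ such that, whenever $\lambda\le t\le d/2$, every partition of $X_{d,t}$ into intervals contains an interval $[\sigma,F]$ with
$$\#\sigma\le mt+|\bq|\qquad\text{and}\qquad\#(F\setminus\sigma)\le m\lambda\,d/t.$$
\end{prop}

Consider an interval of rank $e$ in the power set of a $d$-element set, whose smallest member has $a$ elements. The proportion of the $j$-element subsets which lie in this interval is
$$f(j):=\binom{e}{j-a}\Big/\binom dj\qquad(0\le j\le d),$$
where $\binom ek=0$ unless $0\le k\le e$. We call $f$ the \emph{profile} of the interval. The following lemma says that, for $e$ much larger than $d/t$, the variation of $f$ near $t$ is small compared with its nearby values.

\begin{lem}\label{profile}
Let $N$ be a positive integer. Assume that $4N\le t\le d/2$ and $e\ge16N^3d/t$. Then for $t\le j<t+N$ we have
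$$|f(j+1)-f(j)|\le\frac{f(j-N)+f(j+N+1)}{N}+\frac1{4N^2}\sum_{i=j-N}^{j+N+1}f(i).$$
\end{lem}

\begin{proof}
We may assume that $f(j)$ and $f(j+1)$ are not both zero. Then $a\le j+1$ and $j\le a+e\le d$. For $0\le i<d$ put
$$\alpha_i:=\frac{i+1-a}{i+1},\qquad\beta_i:=\frac{a+e-i}{d-i}.$$
The identity $(k+1)\binom e{k+1}=(e-k)\binom ek$, valid for all integers $k$, gives
\begin{equation}\label{rec}
\alpha_if(i+1)=\beta_if(i).
\end{equation}
We have $\alpha_j,\beta_j\ge0$ and $(j+1)\alpha_j+(d-j)\beta_j=e+1$. Hence
\begin{equation}\label{large}
\max\{\alpha_j,\beta_j\}\ge\frac{e+1}{d+1}\ge\frac ed\ge\frac{16N^3}t.
\end{equation}

Let $|i-j|\le N$. Our assumptions give $i+1\ge t/2$ and $d-i\ge t/2$. Therefore
$$|\alpha_i-\alpha_j|=\frac{a\,|i-j|}{(i+1)(j+1)}\le\frac{2N}t,\qquad
|\beta_i-\beta_j|=\frac{(d-a-e)\,|i-j|}{(d-i)(d-j)}\le\frac{2N}t.$$
Write $\Sigma$ for the sum in the statement, and put $\varepsilon:=\Sigma/(8N^2)$. By \eqref{rec} and \eqref{large},
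$$|\alpha_jf(i+1)-\beta_jf(i)|\le\frac{2N}t\,\Sigma\le\varepsilon\max\{\alpha_j,\beta_j\}\qquad(|i-j|\le N).$$

Assume first that $\alpha_j\ge\beta_j$, and put $r:=\beta_j/\alpha_j\in[0,1]$. Then $|f(i+1)-rf(i)|\le\varepsilon$ for $|i-j|\le N$. Iterating, we get
$$f(j)\le r^Nf(j-N)+\varepsilon(1+r+\cdots+r^{N-1}).$$
Since $N(1-r)r^N\le(1-r)(1+r+\cdots+r^{N-1})\le1$, it follows that
$$|f(j+1)-f(j)|\le\varepsilon+(1-r)f(j)\le\frac{f(j-N)}N+2\varepsilon.$$

If $\alpha_j<\beta_j$, put $r:=\alpha_j/\beta_j$. Then $|f(i)-rf(i+1)|\le\varepsilon$ for $|i-j|\le N$. The same iteration in the opposite direction gives
$$|f(j+1)-f(j)|\le\varepsilon+(1-r)f(j+1)\le\frac{f(j+N+1)}N+2\varepsilon.$$
In both cases the assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{partition}]
Let $\mathcal K$ be the convex cone of real functions on $[\zero,\bq]$ generated by the indicator functions of lines. It is finitely generated, hence closed, and it does not contain $\chi_X$. Let $\delta>0$ be the distance from $\chi_X$ to $\mathcal K$ in the maximum norm. Choose an integer $N\ge\max_lq_l$ with $3|\bq|/N<\delta$, and put $\lambda:=16N^3$.

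Let $\lambda\le t\le d/2$, and suppose that $\cP$ is a partition of $X_{d,t}$ into intervals, none of which has the required properties. Each $D\in\cP$ is a product of intervals $D_l\subset2^{V_l}$. Let $f_{D,l}$ be the profile of $D_l$, and put
$$f_D(j_1,\ldots,j_m):=\prod_{l=1}^mf_{D,l}(j_l)\qquad(0\le j_l\le d).$$
Among the sets having exactly $j_l$ elements in $V_l$ for every $l$, this is the proportion lying in $D$. Since $\cP$ is a partition of $X_{d,t}$, we have
\begin{equation}\label{mass}
\sum_{D\in\cP}f_D\le1\ \text{ everywhere},\qquad
\sum_{D\in\cP}f_D(t\one+\bb)=\chi_X(\bb)\ \text{ for }\bb\in[\zero,\bq].
\end{equation}

Let $\cP'$ consist of those $D\in\cP$ with $f_D(t\one+\bb)\ne0$ for some $\bb\in[\zero,\bq]$. If $D=[\sigma,F]\in\cP'$, then $\#\sigma\le mt+|\bq|$. By our supposition, $D$ has rank greater than $m\lambda d/t$. So we can choose an index $l(D)$ such that $D_{l(D)}$ has rank at least $\lambda d/t$.

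For $D\in\cP'$ and $\bb\in[\zero,\bq]$, put $g_D(\bb):=f_D(t\one+\bb')$, where $\bb'$ is obtained from $\bb$ by replacing the coordinate $l(D)$ by $0$. The function $g_D$ is nonnegative and constant on each line in direction $l(D)$. Hence $g:=\sum_{D\in\cP'}g_D$ belongs to $\mathcal K$.

Fix $\bb\in[\zero,\bq]$. By the equality in \eqref{mass} and telescoping,
$$|\chi_X(\bb)-g(\bb)|\le\sum_{l=1}^m\ \sum_{j=t}^{t+b_l-1}\ \sum_{\substack{D\in\cP'\\ l(D)=l}}
|f_{D,l}(j+1)-f_{D,l}(j)|\prod_{k\ne l}f_{D,k}(t+b_k).$$
Fix $l$ and $j$, and apply Lemma~\ref{profile} to each term of the innermost sum. For every $i$, the inequality in \eqref{mass} gives
$$\sum_Df_{D,l}(i)\prod_{k\ne l}f_{D,k}(t+b_k)\le1.$$
So the innermost sum is at most
$$\frac2N+\frac{2N+2}{4N^2}\le\frac3N.$$
Therefore $|\chi_X(\bb)-g(\bb)|\le3|\bq|/N<\delta$ for all $\bb$. This contradicts the definition of $\delta$.
\end{proof}

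\section{Cohen--Macaulay complexes of small Stanley depth}

From now on, $X\subset[\zero,\bq]\subset\NN^{19}$ is the upper set of Proposition~\ref{gadget}. Let $\lambda$ be the larger of the two constants which Proposition~\ref{partition} assigns to $X$ and to its complement. These data involve no parameter and no choice of field. Put
$$\Gamma_{d,t}:=([\zero,\bq]\setminus X)_{d,t}.$$
Since $X$ is an upper set and $\zero\notin X$, this is a simplicial complex on $19d$ vertices. Its set of nonfaces is $X_{d,t}$.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. For every $d\ge1$ there is a simplicial complex $\Delta$ on $19d$ vertices such that, for every field $\kk$, the ring $\kk[\Delta]$ is Cohen--Macaulay of dimension $d$ and
$$\sdepth\kk[\Delta]\le C\sqrt d,\qquad\sdepth I_\Delta\le C\sqrt d.$$
\end{thm}

\begin{proof}
It suffices to treat all sufficiently large $d$. For the finitely many others, we take the complex of all sets of size at most $d$ on $19d$ vertices, and enlarge $C$.

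Put $t:=\lceil\sqrt d\,\rceil$ and
$$s:=\lfloor19t+|\bq|+19\lambda d/t\rfloor+1.$$
Then $s\le C\sqrt d$ for an absolute constant $C$. For large $d$ we have $\lambda\le t\le d/2$ and $s\le d$.

Let $\Gamma:=\Gamma_{d,t}$. By Proposition~\ref{partition}, every interval partition of $\Gamma$, and every interval partition of $2^V\setminus\Gamma$, contains an interval $[\sigma,F]$ with $\#F<s$. So Lemma~\ref{known}(1) gives
$$\sdepth\kk[\Gamma]<s,\qquad\sdepth I_\Gamma<s.$$
On the other hand, $\depth\kk[\Gamma]\ge d$ by Proposition~\ref{depth}.

Now put $\Delta:=\Gamma^{\le d}$. By Lemma~\ref{known}(3), $\kk[\Delta]$ is Cohen--Macaulay of dimension $d$. Since $s\le d$, the complexes $\Delta$ and $\Gamma$ have the same faces and the same nonfaces of size at most $s$. By Lemma~\ref{known}(2), both $\kk[\Delta]$ and $I_\Delta$ have Stanley depth less than $s$.
\end{proof}

In the theorem we have $\depth I_\Delta=d+1$. Together with Proposition~\ref{lower}, this settles the order of magnitude in each of the usual squarefree settings.

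\begin{cor}
Over any field, the least Stanley depth of a module of depth $d$ is $\Theta(\sqrt d)$ as $d\to\infty$ in each of the following classes, where the number of variables is unrestricted:
\begin{enumerate}
\item squarefree modules;
\item Stanley--Reisner rings;
\item Cohen--Macaulay Stanley--Reisner rings;
\item squarefree monomial ideals.
\end{enumerate}
\end{cor}

All the larger values up to $d$ occur as well.

\begin{cor}
For all positive integers $d,s$ with $C\sqrt d\le s\le d$, there is a Cohen--Macaulay Stanley--Reisner ring of dimension $d$ and Stanley depth $s$.
\end{cor}

\begin{proof}
Take $\Delta$ as in Theorem~\ref{main}. Passing to a cone raises both the depth and the Stanley depth by one \cite[Lemma~3.6]{HVZ}. So some iterated cone $\Delta'$ has Stanley depth $s$ and depth at least $d$. By Lemma~\ref{known}, $\kk[(\Delta')^{\le d}]$ is Cohen--Macaulay of dimension $d$ and has Stanley depth at least $s$. Equality follows from Lemma~\ref{known}(2) if $s<d$, and from the dimension if $s=d$.
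\end{proof}

We also record the Alexander dual statement. For a squarefree module $M$, let $\hreg M$ be the minimum, over all Stanley decompositions, of the largest total degree of an element $m_i$. It is at most $n$, and Soleyman Jahan \cite{SJ} conjectured that it is at most $\reg M$. In the squarefree case, \cite[Theorems~2.7 and 3.13]{OY} read
$$\reg M+\depth\sA_\one(M)=n,\qquad\hreg M+\sdepth\sA_\one(M)=n.$$

\begin{cor}
For every $d\ge1$ there is a squarefree monomial ideal $J$ in $19d$ variables, with a linear resolution, such that
$$\reg J=18d\qquad\text{and}\qquad\hreg J\ge19d-C\sqrt d.$$
\end{cor}

\begin{proof}
Take $\Delta$ as in Theorem~\ref{main}, and put $J:=\sA_\one(\kk[\Delta])$. The generators of $J$ correspond to the complements of the facets of $\Delta$, so they have degree $18d$. The two equations above give the values asserted, and $\reg J=18d$ means that the resolution is linear.
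\end{proof}

\begin{rem}
We have not tried to optimize $C$ or the number $19$, and the proof gives a large value of $C$. It does not determine the best constant in front of $\sqrt d$. Nor does it decide whether a squarefree monomial ideal in $n$ variables can have depth $n-o(n)$ and Stanley depth $o(n)$.
\end{rem}

\section{Partitions of $k$-fold acyclic complexes}

\begin{dfn}[Stanley \cite{St93}]
A simplicial complex $\Delta$ is \emph{$k$-fold acyclic} over $\kk$ if $\widetilde H_*(\lk_\Delta\sigma;\kk)=0$ for all $\sigma\in\Delta$ with $\#\sigma<k$.
\end{dfn}

Stanley proved that an acyclic complex has a partition into intervals of rank $1$, and conjectured that a $k$-fold acyclic complex has one into intervals of rank $k$. The counterexamples of \cite{DG} show that rank $k$ is not always attainable. By taking $t$ proportional to $d$ in our construction, we see that the attainable rank need not grow at all.

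\begin{thm}\label{acyclic}
There is an absolute constant $C'$ with the following property. For every $k\ge1$ there is a simplicial complex which is $k$-fold acyclic over every field, and in which every partition into intervals contains an interval of rank at most $C'$.
\end{thm}

\begin{proof}
Take an even integer $d\ge\max\{k,2\lambda\}$, and put $\Gamma:=\Gamma_{d,d/2}$. By Proposition~\ref{partition}, every interval partition of $\Gamma$ contains an interval of rank at most $C':=38\lambda$.

It remains to show that $\Gamma$ is $d$-fold acyclic. Write $\Gamma\setminus\rho$ for the subcomplex induced on $V\setminus\rho$. We prove by induction on $\#\sigma$ that $\lk_{\Gamma\setminus\rho}\sigma$ is acyclic whenever $\sigma\in\Gamma\setminus\rho$ and $\#\sigma+\#\rho<d$.

Let $\sigma=\emptyset$. The set $V\setminus\rho$ meets every block, so it is not a Betti degree of $\kk[\Gamma]$ by Proposition~\ref{depth}. By Hochster's formula \cite[Theorem~5.5.1]{BH}, this says that $\Gamma\setminus\rho$ is acyclic.

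If $\sigma\ne\emptyset$, choose $i\in\sigma$ and put $\Lambda:=\lk_{\Gamma\setminus\rho}(\sigma\setminus\{i\})$. Both $\Lambda$ and its deletion $\Lambda\setminus\{i\}$ are acyclic by induction. The complex $\Lambda$ is the union of this deletion and the star of $i$, which is a cone. Their intersection is $\lk_\Lambda\{i\}=\lk_{\Gamma\setminus\rho}\sigma$, and the Mayer--Vietoris sequence shows that it is acyclic.
\end{proof}

\end{document}
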